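\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\RRe}{Re}
\DeclareMathOperator{\IIm}{Im}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\vk}{\varkappa}
\newcommand{\vep}{\varepsilon}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\EE}{\mathsf{E}}
\newcommand{\head}[1]{\bigskip\begin{center}\textbf{#1}\end{center}}
\newcommand{\st}[1]{\medskip\textbf{#1.}}
\newcommand{\pf}{\medskip\emph{Proof.} }
\newcommand{\eop}{\hfill$\square$}
\begin{document}

\begin{center}
\textbf{On the Intervals of Constant Sign of the Argument\\ of the Riemann Zeta Function}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\textbf{Abstract.} We determine how rarely the function $S(t)=\pi^{-1}\arg\zeta(\frac12+it)$ keeps its sign on an interval of given length $H$. The set of $t\in[T,2T]$ for which $S$ has no sign change on $[t,t+H]$ has measure
\[
T\exp\bigl(-(\ln\ln T)^{(1+o(1))\vk(H)}\bigr),\qquad
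\vk(H)=\frac{\pi}{\arcsin\bigl(1/\cosh(\pi H/2)\bigr)}.
\]
The result is unconditional. It holds for every fixed $H>0$ and for growing $H=o(\ln\ln\ln T)$. The same formula counts long runs of consecutive exceptions to Gram's law.

\head{Introduction}

This paper concerns the distances between sign changes of the remainder in the Riemann--von Mangoldt formula. We begin with the necessary definitions.

\st{Definition 1} Let $N(t)$ count, with multiplicity, the zeros $\beta+i\gamma$ of $\zeta(s)$ with $0<\gamma\le t$. Let $\vartheta(t)$ be the continuous argument of $\pi^{-it/2}\Gamma(\frac14+\frac{it}2)$ with $\vartheta(0)=0$. The function $S(t)$ is defined by
\[
N(t)=\pi^{-1}\vartheta(t)+1+S(t).
\]

Away from the ordinates $\gamma$ one has $\pi S(t)=\IIm\ln\zeta(\frac12+it)$, and we use this equality for negative $t$ as well. It is classical that $S(t)\ll\ln(|t|+2)$.

\st{Definition 2} We say that $S$ has \emph{at most $r$ sign changes} on an interval if the interval can be cut into at most $r+1$ subintervals, on each of which either $S\ge0$ or $S\le0$. By $M_r(T,H)$ we denote the measure of the set of $t\in[T,2T]$ such that this holds on $[t,t+H]$.

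\medskip
Selberg \cite{Sel} proved that the sign changes of $S(t)$ are on average much closer together than any fixed distance. Karatsuba \cite{Kar} obtained results of this kind for shorter ranges of $t$. Such theorems give no upper bound for $M_0(T,H)$, since the sign changes may gather in clusters.

Korolev \cite{Kor05} showed that almost every $t$ lies within $4.39\ln\ln\ln\ln t$ of a sign change. Boyarinov \cite{Boy} estimated the exceptional set. In our notation his result gives
\begin{equation}\label{boy}
M_0(T,\,8.78\ln\ln\ln\ln T)\ll\frac{T}{\ln\ln T\,\sqrt{\ln\ln\ln T}}.
\end{equation}
For fixed $H$, the relation $M_0(T,H)=o(T)$ follows from the joint limit theorem of Bourgade \cite{Bou}. Under the Riemann hypothesis it also follows from the theorem of Najnudel \cite{Naj}, by which the extreme values of $\pi S$ on a typical interval of length $H$ are close to $\pm\ln\ln T$. These works leave open the true size of $M_0(T,H)$.

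We find this size. Put $L=\ln\ln T$ and
\[
\alpha=\alpha(H)=\arcsin\frac1{\cosh(\pi H/2)},\qquad \vk=\vk(H)=\frac\pi\alpha .
\]
We prove that, for each fixed $r\ge0$ and $1\ll H=o(\ln L)$,
\begin{equation}\label{main}
M_r(T,H)=T\exp\bigl(-L^{(1+o(1))\vk(H)}\bigr).
\end{equation}
The function $\vk$ increases from $\vk(+0)=2$. One has $\vk(1)=7.66\ldots$, and $\vk(H)\sim\frac\pi2e^{\pi H/2}$ as $H\to\infty$. Thus the left side of (\ref{boy}) is in fact
\[
T\exp\Bigl(-\exp\bigl((\tfrac\pi2+o(1))(\ln\ln\ln T)^{1+4.39\pi}\bigr)\Bigr).
\]

The formula (\ref{main}) has two sources. First, the large primes make $S$ oscillate with amplitude about $L$. So $S$ can stay positive only if the remaining primes lift it by that amount on the whole interval. This effect is known as entropic repulsion. For the planar Gaussian free field, with variance of order $L$, it leads to a probability of the form $\exp(-cL^2)$; see Bolthausen, Deuschel and Giacomin \cite{BDG}. Second, each prime $p$ contributes only $O(p^{-1/2})$. Hence the low frequencies $\ln p$ cannot supply the lift, and it has to be assembled from rapidly oscillating terms. This raises the exponent from $2$ to $\vk(H)$. A related effect for Gaussian processes with a spectral gap was studied in \cite{FF}.

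\st{Definition 3} The \emph{Gram point} $t_n>7$ is defined by $\vartheta(t_n)=\pi(n-1)$. Let $\gamma_1\le\gamma_2\le\ldots$ be the positive ordinates of zeros. As in \cite{Kor10}, the ordinate $\gamma_n$ \emph{obeys Gram's law} if $t_{n-1}<\gamma_n\le t_n$.

\medskip
Almost all ordinates violate this law (see \cite{Kor10}). We show that unbroken runs of $H\ln T/(2\pi)$ violations are nevertheless very rare: their number is again given by the right side of (\ref{main}).

The paper has four sections. In \S\,1 we collect mean value estimates and approximate formulae for $S(t)$. The upper bound (Theorem 1) is proved in \S\,2. The lift is detected there by a polynomial of degree $L^{1-o(1)}$, and is then tested against an analogue of the Dolph--Chebyshev kernel for a strip. The resulting sum is split into a bounded part and a subgaussian part, as in \cite{MO}. The lower bound (Theorem 2) is proved in \S\,3. We construct the lift explicitly, impose it by Soundararajan's resonance method \cite{Sou}, and control the zeros off the critical line by a mollifier. In \S\,4 we deduce (\ref{main}) (Theorem 3) and the statement on Gram's law (Theorem 4).

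\medskip
\textsc{Notations.} The numbers $H_0>0$, $0<\vep<0.1$ and the integer $r\ge0$ are fixed, and implied constants may depend on them. We let $T\to\infty$ and suppose throughout that
\begin{equation}\label{range}
H_0\le H=o(\ln L).
\end{equation}
We put $\ell=\ln T$, $h=H/2$, $U=L^{2\vk}$. By (\ref{range}),
\[
\vk=L^{o(1)},\qquad U\ge L^4,\qquad \ln U=L^{o(1)},\qquad U=\ell^{\,o(1)}.
\]
The symbols $\PP$ and $\EE$ denote normalized measure and mean value for $t\in[T,2T]$. The $X(p)$ are independent random variables, uniform on the unit circle, and $X(n)$ is completely multiplicative. Their expectation is $\mathbb E$. If $f(t)$ is a polynomial in the quantities $p^{-it}$ and their conjugates, then $f(X)$ is obtained by writing $X(p)$ for $p^{-it}$, and $\|f\|_q=(\mathbb E|f(X)|^q)^{1/q}$. Finally, $\widehat w(\xi)=\int w(u)e^{-iu\xi}du$.

\head{\S\,1. Auxiliary Assertions}

Termwise integration shows that a sum $f(t)=\sum_{m,n\le N}c(m,n)(m/n)^{-it}$ satisfies
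\begin{equation}\label{mv}
\EE f=\mathbb Ef(X)+O\Bigl(\frac NT\sum|c(m,n)|\Bigr).
\end{equation}

\st{Lemma 1} \emph{Let $f$ be a polynomial of degree at most $d$ in the quantities $p^{\pm it}$, $p\le z$. If $q\ge2$ is even and $z^{2dq}\le\sqrt T$, then}
\[
\PP\bigl(|f|>e\,q^{d/2}\|f\|_2\bigr)\le2e^{-q}.
\]

\pf By Weissler's theorem \cite{Wei}, the Poisson operator of radius $(q-1)^{-1/2}$ is a contraction from $L^2$ to $L^q$ on the circle. The same is then true on a product of circles, whence $\|f\|_q\le q^{d/2}\|f\|_2$. There are at most $z^{2d}$ monomials in $f$, so the moduli of its coefficients have sum at most $z^d\|f\|_2$. Now (\ref{mv}) gives $\EE|f|^q\le2q^{dq/2}\|f\|_2^q$, and Markov's inequality applies. \eop

\st{Lemma 2} \emph{Let $\frac12+\frac1\ell\le\sigma\le\frac34$ and $Z=\sum_{n\ge1}X(n)n^{-\sigma}$. Let $B(t)$ and $C(t)$ be sums of the form $\sum_{n\le T^{1/50}}c_nn^{-it}$ with $\sum|c_n|\le T^{1/50}$. Then}
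\[
\EE|\zeta(\sigma+it)B(t)-C(t)|^2\le\mathbb E|ZB(X)-C(X)|^2+O(T^{-1/4}).
\]

\pf For $m,n\le T$ put $\rho=(m,n)^2/(mn)$. By \cite[Lemma 4]{RS},
\[
\EE\Bigl(\frac mn\Bigr)^{it}|\zeta(\sigma+it)|^2=\zeta(2\sigma)\rho^{\sigma}
+\zeta(2-2\sigma)\rho^{1-\sigma}\,\EE\Bigl(\frac t{2\pi}\Bigr)^{1-2\sigma}
+O\bigl(T^{-\sigma+0.01}\min(m,n)\bigr).
\]
The first term contributes exactly $\mathbb E|ZB(X)|^2$ to $\EE|\zeta B|^2$. The kernel
\[
\rho^{1-\sigma}=\prod_pp^{-(1-\sigma)|v_p(m)-v_p(n)|}
\]
is positive semidefinite, and $\zeta(2-2\sigma)<0$. So the contribution of the second term is not positive. In the cross term we insert $\zeta(\sigma+it)=\sum_{n\le T}n^{-\sigma-it}+O(T^{-\sigma})$ (see \cite[Theorem 4.11]{Tit}) and integrate termwise. For $\EE|C|^2$ we use (\ref{mv}). All the errors are $O(T^{-1/4})$. \eop

\st{Definition 4} For a zero $\beta+i\gamma$ write $\delta=\beta-\frac12$. A point $t$ is \emph{regular} if
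\[
\sum_{\delta>U^2/\ell}\frac{T^{\delta/8}}{1+(\gamma-t)^2}\le\frac1\ell .
\]

\st{Lemma 3} \emph{One has $\PP(t\text{ is not regular})\le e^{-U}$.}

\pf By Selberg's density theorem \cite{Sel}, the number of zeros with $|\gamma|\le3T$ and $\delta>j/\ell$ is $O(T\ell e^{-j/4})$. The zeros with $|\gamma|>3T$ contribute $O(T^{-1/2})$ to the sum. Hence its mean value is $O(\ell e^{-U^2/8})$, and Markov's inequality applies. \eop

\medskip
Fix an even function $k\ge0$ with $\int k=1$ such that $\widehat k$ is smooth and supported in $[-1,1]$. Put
\[
D=\ell^{1/3},\quad K(v)=Dk(Dv),\quad z=e^D,\quad z_1=\exp(\ell^{1/6}),\quad k_p=\widehat k\Bigl(\frac{\ln p}D\Bigr),
\]
\[
V(t)=\IIm\sum_{p\le z_1}\frac{k_p}{p^{1/2+it}},\qquad
W(t)=\IIm\sum_{z_1<p\le z}\frac{k_p}{p^{1/2+it}}.
\]

\st{Lemma 4} \emph{Outside a set of $\PP$-measure $O(e^{-U})$ we have, for all $|u|\le h$,}
\[
\pi\int_{-\infty}^\infty S(t+u+v)K(v)\,dv=V(t+u)+W(t+u)+O(\ln L).
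\]

\pf Put $\tau=t+u$. The convolution formula of Selberg and Tsang \cite[Lemma 5]{Tsa} reads
\begin{multline*}
\int_{-\infty}^\infty\ln\zeta(\tfrac12+i(\tau+v))K(v)\,dv=\sum_{n\ge2}\frac{\Lambda(n)\widehat K(\ln n)}{n^{1/2+i\tau}\ln n}\\
+2\pi\sum_{\delta>0}\int_0^\delta K(\gamma-\tau-ia)\,da
+O\Bigl(\max_{0\le a\le3/2}|K(\tau-ia)|\Bigr).
\end{multline*}
The last term is $o(1)$. We take imaginary parts. Since $K$ is real on the real line,
\[
\IIm K(x-ia)\ll\frac{aD^2e^{aD}}{1+D^2x^2}.
\]
So a zero contributes $O\bigl(H^2(D\delta)^2e^{D\delta}/(1+(\gamma-t)^2)\bigr)$. The zeros with $\delta\le U^2/\ell$ give in total $O(H^2D^2U^4/\ell)=o(1)$. For regular $t$ the other zeros give $O(H^2/\ell)$.

It remains to remove the prime powers. The cubes and higher powers, together with the squares of $p\le U^2$, give $O(\ln L)$. The squares of $p>U^2$ form a linear polynomial in the $p^{-2it}$, of norm at most $1/U$ and with derivative $O(D)$. We apply Lemma 1 to it, with $2T$ in place of $T$ and $2U\le q\le2U+2$, at the points $u$ of a grid of step $1/\ell$. Outside a set of measure $O(H\ell e^{-2U})$ this polynomial is then $O(1)$ for all $|u|\le h$. \eop

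\st{Lemma 5} \emph{Let $\tau\ge2$ not be an ordinate, and let $2\le x\le\tau^2$. Suppose that there is no zero with $\delta>2/\ln x$ and $|\gamma-\tau|\le x^{3\delta}/\ln x$. Then, with $\sigma_1=\frac12+4/\ln x$,
\[
\pi S(\tau)=\IIm\sum_{2\le n\le x^3}\frac{\Lambda_x(n)}{n^{\sigma_1+i\tau}\ln n}
+O\Bigl(\frac1{\ln x}\Bigl|\sum_{n\le x^3}\frac{\Lambda_x(n)}{n^{\sigma_1+i\tau}}\Bigr|+\frac{\ln\tau}{\ln x}\Bigr).
\]
Here the weights satisfy $0\le\Lambda_x(n)\le\Lambda(n)$, and $\Lambda_x(n)=\Lambda(n)$ for $n\le x$.}

\medskip
This is a special case of Selberg's approximate formula \cite[Theorem 2]{Sel}.

Both bounds in (\ref{main}) will come from the function
\[
\varphi(u)=\arccos\frac{\cosh\pi u}{\cosh\pi h},\qquad -\tfrac12\le\IIm u\le0 .
\]
We take the principal branch, and on the real line we take limits from below. Inside the strip the fraction has positive real part and avoids $[1,\infty)$. On the lower edge it is purely imaginary. This gives the following properties.

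\medskip
(a) $\varphi$ is analytic in the open strip and continuous in the closed strip. Also $0\le\RRe\varphi\le\pi/2$, and $\RRe\varphi=\pi/2$ on the line $\IIm u=-\frac12$.

(b) $\varphi$ is real on the segments $[-h,h]$ and $[-i/2,0]$. Its maximum on $[-h,h]$ is $\varphi(0)=\pi/2-\alpha$, and $\varphi(u)=\varphi(0)+O(|u|)$ near $0$, uniformly for $H\ge H_0$.

(c) $\varphi$ is purely imaginary for real $|u|\ge h$. On each real interval of unit length it is absolutely continuous, with variation $O(1)$.

\head{\S\,2. The Upper Bound}

The next lemma shows that a sign condition on $V+W$ forces $V$ to be large on average. Its exceptional set is much smaller than the measure in (\ref{main}).

\st{Lemma 6} \emph{Let $w$ be a real function on $[-h,h]$ with $\int|w|=1$ and $|w|\le L$, and let $\chi=\sgn w$. Outside a set of $\PP$-measure at most $2e^{-U}$, the condition
\begin{equation}\label{cond}
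\chi(u)\bigl(V(t+u)+W(t+u)\bigr)\ge-4\sqrt L\qquad(|u|\le h)
\end{equation}
implies the inequality}
\begin{equation}\label{lift}
\int w(u)V(t+u)\,du\ge\frac L{6\ln U}.
\end{equation}

\pf Put $s^2=\|W\|_2^2=L/12+O(1)$ and $d=[L/\ln^2U]$. Let $\mathcal N$ be a standard normal variable and $a_n=\mathbb E(\sqrt d+\mathcal N)^n$. Then $a_{n+1}=\sqrt d\,a_n+na_{n-1}$, which gives
\[
\sqrt d\,a_{2d-1}\le a_{2d}\le3\sqrt d\,a_{2d-1}.
\]
Define
\[
\psi(x)=\frac{(\sqrt d-x/s)^{2d}}{a_{2d}},\qquad \mu=\frac{2ds\,a_{2d-1}}{a_{2d}}\ge\frac23s\sqrt d\ge\frac{0.19L}{\ln U}.
\]
The polynomials $\psi_1(x)=\psi(x)-1$ and $\psi_2(x)=x\psi(x)+\mu$ have mean zero at $x=s\mathcal N$; for $\psi_2$ this follows by Gaussian integration by parts. Consider
\[
f(t)=\int|w(u)|\Bigl((\chi V+4\sqrt L)\,\psi_1(\chi W)+\psi_2(\chi W)\Bigr)du,
\]
where $V$ and $W$ are taken at $t+u$. We multiply (\ref{cond}) by $|w|\psi(\chi W)\ge0$ and integrate. The result is
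\[
\int w(u)V(t+u)\,du\ge\mu-4\sqrt L-f(t).
\]
Since $\sqrt L=o(\mu)$, it is enough to prove that $\PP(|f|>1)\le2e^{-U}$.

We estimate $\|f\|_2$. Let $V_u,W_u$ be the random variables that correspond to $V(t+u),W(t+u)$. The families $(V_u)$ and $(W_u)$ are independent, and $\mathbb EV_u^2\ll L$. By the prime number theorem and integration by parts, for $|v|\le H$,
\[
c(v):=\mathbb EW_uW_{u+v}=\frac12\sum_{z_1<p\le z}\frac{k_p^2\cos(v\ln p)}p\ll\min\Bigl(L,\frac1{|v|\,\ell^{1/6}}\Bigr).
\]
Every joint cumulant of $W_u,W_{u+v}$ of order $j\ge3$ is
\[
\ll j^{2j}\sum_{p>z_1}p^{-3/2}\ll j^{2j}z_1^{-1/2}.
\]
Let $i,i'\in\{1,2\}$. We expand $\mathbb E\,\psi_i(\pm W_u)\psi_{i'}(\pm W_{u+v})$ into moments, and the moments into products of cumulants. The terms that contain neither $c(v)$ nor a cumulant of order at least $3$ add up to the same expression for two independent normal variables, which is zero. The number of terms, the coefficients and the products of the remaining factors are all at most $L^{O(d)}=\ell^{\,o(1)}$. Hence
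\[
\mathbb E\,\psi_i(\pm W_u)\psi_{i'}(\pm W_{u+v})\ll\ell^{\,o(1)}\bigl(|c(v)|+z_1^{-1/2}\bigr).
\]
Integrating against $|w(u)w(u+v)|$ and using $|w|\le L$, we get $\|f\|_2^2\le\ell^{-1/6+o(1)}$.

The degree of $f$ is at most $2d+1$. For even $q\in[U,U+2]$ we have $q^{d+1/2}=\ell^{\,o(1)}$ and $z^{2(2d+1)q}=T^{o(1)}$. So Lemma 1 gives the required bound. \eop

\st{Theorem 1} \emph{Let $\mathcal E$ be the set of $t$ for which $[t-h,t+h]$ can be cut into at most $r+1$ intervals, on each of which either $S\ge-\sqrt L$ or $S\le\sqrt L$. Then, for large $T$,}
\[
\PP(\mathcal E)\le\exp\bigl(-\tfrac12L^{(1-\vep)\vk}\bigr).
\]

\pf Let $t\in\mathcal E$ lie outside the exceptional set of Lemma 4. By merging neighbours we may assume that the two types of intervals alternate. Put $\eta=\ell^{-1/4}$ and round the cut points, measured from $t$, to multiples $u_i$ of $\eta$. Set
\[
g(u)=\pm\prod_i(u-u_i),\qquad \Omega=\{u:\ |u|\le h-\eta,\ |u-u_i|\ge2\eta\text{ for all }i\}.
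\]
We choose the sign so that $\sgn g(u)\,S(t+u+v)\ge-\sqrt L$ for $u\in\Omega$ and $|v|<\eta$. The range $|v|\ge\eta$ contributes $o(1)$ to the integral in Lemma 4, because $D\eta=\ell^{1/12}$ and $k$ decays faster than any power. Therefore
\begin{equation}\label{ong}
\sgn g(u)\,\bigl(V(t+u)+W(t+u)\bigr)\ge-4\sqrt L\qquad(u\in\Omega).
\end{equation}
There are $\ell^{O(1)}$ possible polynomials $g$. We fix one and estimate the measure of the set where (\ref{ong}) holds.

Put $\lambda=(1-\vep)\alpha^{-1}\ln L$. Then $\lambda=L^{o(1)}$ and
\begin{equation}\label{lam}
e^{\lambda\alpha}=L^{1-\vep},\qquad e^{2\lambda\varphi(0)}=L^{(1-\vep)(\vk-2)}\le\sqrt U .
\end{equation}
Define
\[
G(u)=g(u)e^{-u^2/H^2}\cosh\lambda\varphi(u),\qquad I=\int_\Omega|G(u)|\,du .
\]
Let $w=G/I$ on $\Omega$ and $w=0$ elsewhere. By (b), integration over $|u|\le1/\lambda$ gives $I\gg\lambda^{-r-1}e^{\lambda\varphi(0)}$. Consequently $|G|/I\le L^{o(1)}$ on $[-h,h]$. Also $\sgn w=\sgn g$ on $\Omega$. By Lemma 6, the condition (\ref{ong}) implies (\ref{lift}) outside a set of measure $2e^{-U}$. The left side of (\ref{lift}) equals
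\begin{equation}\label{lin}
\IIm\sum_{p\le z_1}k_p\,\widehat w(\ln p)\,p^{-1/2-it}.
\end{equation}

Write $\widehat w=w_1-w_2-w_3$, where the three terms are the integrals of $I^{-1}G(u)e^{-iu\xi}$ over $\mathbb R$, over $|u|>h$, and over $[-h,h]\setminus\Omega$. In $w_1$ we move the contour to $\IIm u=-\frac12$ and use (a). In $w_2$ we integrate by parts and use (c), noting that $|\cosh\lambda\varphi|\le1$ and $|\sinh\lambda\varphi|\le1$ there. The integral $w_3$ is taken over a set of measure $O(\eta)$. For $\xi>0$ we obtain
\[
|w_1(\xi)|\le L^{o(1)}e^{\lambda\alpha-\xi/2},\qquad
|w_2(\xi)|\le L^{o(1)}\frac{e^{-\lambda\varphi(0)}}\xi,\qquad
|w_3(\xi)|\le L^{o(1)}\eta .
\]
The terms of (\ref{lin}) that come from $w_1$ and $p\le U^2$ are bounded, for every $t$, by
\[
L^{1-\vep+o(1)}\sum_{p\le U^2}\frac1p=L^{1-\vep+o(1)}.
\]
The other terms form a polynomial $f$ of degree one. Since $\sum_p1/(p\ln^2p)$ converges, (\ref{lam}) gives
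\[
\|f\|_2^2\le L^{o(1)}\bigl(L^2U^{-2}+e^{-2\lambda\varphi(0)}+L\eta^2\bigr)\le L^{-(1-\vep)(\vk-2)+o(1)}.
\]
Let $q$ be the least even number exceeding $L^{(1-\vep)\vk}$. By Lemma 1, $|f|\le L^{1-\vep+o(1)}$ outside a set of measure $2e^{-q}$. In that case (\ref{lift}) fails, because its right side is $L^{1-o(1)}$.

Summing over $g$, we find $\PP(\mathcal E)\ll\ell^{O(1)}(e^{-q}+e^{-U})$. As $q\ge L^{1.8}$, the theorem follows. \eop

\head{\S\,3. The Lower Bound}

In this section we put
\[
\lambda=\frac{(1+2\vep)\ln L}\alpha,\qquad A=e^{\pi\lambda/2},\qquad y=e^{A+1},\qquad Y=L^{1+\vep}.
\]
Thus $H\ll\lambda=L^{o(1)}$ and $A^2=L^{(1+2\vep)\vk}\le U^{0.6}$.

\st{Lemma 7} \emph{There are complex numbers $m_p$, $p\le y$, such that $|m_p|\le\frac12$, $\sum|m_p|^2=o(A^2)$ and}
\[
\IIm\sum_{p\le y}m_pp^{-1/2-iu}\ge L^{1+2\vep-o(1)}\qquad(|u|\le h).
\]

\pf In the strip $-\frac12\le\IIm u\le0$ consider
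\[
F(u)=e^{-u^2/H^2}\int_{-i/2}^u e^{\lambda(\pi/2-\varphi(v))}\,dv .
\]
For real $|u|\le h$ we integrate from $-i/2$ to $0$ and then from $0$ to $u$. By (b), the second part is real, and so
\begin{equation}\label{imF}
\IIm F(u)=e^{-u^2/H^2}\int_0^{1/2}e^{\lambda(\pi/2-\varphi(-iv))}dv\gg\frac{e^{\lambda\alpha}}\lambda=\frac{L^{1+2\vep}}\lambda .
\end{equation}
Let $a(\xi)=(2\pi)^{-1}\int_{\mathbb R}F(u)e^{iu\xi}du$. By (a), the integrand in the definition of $F$ has modulus $1$ on the lower edge and at most $A$ in the whole strip. We can either move the contour to the lower edge, or integrate by parts twice and use (c). This gives
\[
a(\xi)\ll\lambda^3\min\Bigl(e^{\xi/2},\frac A{1+\xi^2}\Bigr).
\]
By Fourier inversion, for any fixed $\xi_0$ and real $u$,
\[
F(u)=\int_{\xi_0}^Aa(\xi)e^{-iu\xi}d\xi+O(\lambda^3).
\]

We now replace the frequencies $\xi$ by logarithms of primes. Put $\Delta=e^{-\xi/3}$. By Ingham's theorem \cite{Ing}, the prime number theorem holds in the intervals $[x,x+x^\theta]$ with $\theta>5/8$. Hence, if $\xi\ge\xi_0$ and $\xi_0$ is large, each of the intervals $[\xi-\Delta,\xi)$ and $(\xi,\xi+\Delta]$ contains $\gg\Delta e^\xi/\xi$ numbers $\ln p$. A suitable convex combination $\nu_\xi$ of the uniform distributions on these two sets of primes satisfies
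\[
\sum_p\nu_\xi(p)=1,\qquad\sum_p\nu_\xi(p)\ln p=\xi,\qquad\nu_\xi(p)\ll\frac\xi{\Delta e^\xi}.
\]
By Taylor's formula, $\sum_p\nu_\xi(p)p^{-iu}=e^{-iu\xi}+O(H^2e^{-2\xi/3})$ for $|u|\le h$. Put $c_p=\sqrt p\int_{\xi_0}^Aa(\xi)\nu_\xi(p)\,d\xi$. Then $c_p=0$ for $p>y$, and
\[
\sum_pc_pp^{-1/2-iu}=F(u)+O(\lambda^5),\qquad c_p\ll\lambda^3\min\Bigl(\ln p,\frac A{\sqrt p\,\ln p}\Bigr).
\]
In particular $c_p\ll\lambda^4$ and $\sum|c_p|^2\ll\lambda^6A^2$. In view of (\ref{imF}), we may take $m_p=\lambda^{-5}c_p$. \eop

\medskip
Choose $b_p$ with $\overline b_p/(1+|b_p|^2)=m_p$ and $|b_p|\le2|m_p|$. Define
\[
R(t)=\prod_{p\le y}\frac{1+b_pp^{-it}}{(1+|b_p|^2)^{1/2}},\qquad \Pi(s)=\prod_{p\le y}(1-p^{-s}).
\]
Then $|R(X)|^2$ is a probability density. Under this density the $X(p)$ are still independent. Their means are $m_p$ for $p\le y$ and $0$ for $p>y$.

Let $J=[U^3]$. Denote by $R_J$ and $\Pi_J$ the sums of the terms of degree at most $J$ in the expanded products. If every $X(p)$ is multiplied by a number $\omega$ with $|\omega|=2$, the $L^8$ norms of $R$ and of $\Pi(\sigma+it)$, $\sigma\ge\frac12$, remain $e^{o(A^2)}$. Cauchy's formula in $\omega$ bounds the norm of the part of degree $j$ by $2^{-j}e^{o(A^2)}$. Therefore
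\begin{equation}\label{trunc}
\|R-R_J\|_8+\|\Pi-\Pi_J\|_8\le e^{-J/2}.
\end{equation}
The truncated polynomials have length at most $y^J=T^{o(1)}$.

\st{Definition 5} For a set $\mathcal E\subset[T,2T]$ we put $\PP^*(\mathcal E)=\EE\bigl(1_{\mathcal E}|R_J|^2\bigr)$.

\medskip
By (\ref{mv}) and (\ref{trunc}), the total mass of $\PP^*$ is $1+o(1)$, and $\EE|R_J|^4\le e^{A^2}$. Cauchy's inequality gives
\begin{equation}\label{cs}
\PP^*(\mathcal E)^2\le e^{A^2}\PP(\mathcal E).
\end{equation}
The next lemma shows that the weight does not concentrate near zeros that lie far from the critical line.

\st{Lemma 8} \emph{Outside a set of $\PP^*$-measure $o(1)$, there is no zero with $\delta>Y/\ell$ and $|\gamma-t|\le T^{\delta/500}$.}

\pf If such a zero has $\delta>U^2/\ell$, then $t$ is not regular. By Lemma 3 and (\ref{cs}), these $t$ have $\PP^*$-measure $o(1)$.

For the remaining zeros let $N=T^{1/100}$ and $B(s)=\sum\mu(n)n^{-s}$, where $\mu$ is the M\"obius function and the sum is over $n\le N$ with no prime factor $p\le y$. Put
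\[
\Phi(s)=\zeta(s)\Pi_J(s)B(s)-1 .
\]
We claim that, for $\sigma=\frac12+j/\ell$ with $1\le j\le2U^2$, and for $|v|\le e^{U^2}$,
\begin{equation}\label{moll}
\EE\,|\Phi(\sigma+i(t+v))|^2|R_J(t)|^2\ll\ell^4e^{-j/100}.
\end{equation}

The substitution $t\to t-v$ multiplies $b_p$ by $p^{iv}$, which affects none of the estimates below. It also moves the ends of the interval by $T^{o(1)}$. By the convexity bound for $\zeta$, this changes the mean by $O(T^{-1/4})$. So we may take $v=0$.

By Lemma 2 it suffices to estimate $\|(Z\Pi_JB-1)R_J\|_2$. The $L^8$ norms of $Z$, $\Pi$ and $B$ are $\ell^{O(1)}$, and that of $R$ is $e^{o(A^2)}$. By (\ref{trunc}) and H\"older's inequality, replacing $\Pi_J,R_J$ by $\Pi,R$ changes the norm by $O(e^{-U^2})$. Now
\[
Z\Pi B-1=\sum_{n>N}c(n)X(n)n^{-\sigma},
\]
where $|c(n)|$ does not exceed the divisor function $d(n)$, and only primes $p>y$ occur. This sum is independent of $R(X)$. Hence
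\[
\|(Z\Pi B-1)R\|_2^2\le\sum_{n>N}\frac{d^2(n)}{n^{2\sigma}}\le N^{1/2-\sigma}\zeta^4(\sigma+\tfrac12)\ll\ell^4e^{-j/100},
\]
and (\ref{moll}) follows.

At a zero of $\zeta$ we have $|\Phi|=1$. By subharmonicity, the integral of $|\Phi|^2$ over the disc of radius $1/\ell$ about the zero is at least $\pi/\ell^2$. Suppose that $j<\delta\ell\le j+1$ and $|\gamma-t|\le T^{\delta/500}$. Then the disc lies in the rectangle
\[
j-1\le(\RRe s-\tfrac12)\ell\le j+2,\qquad|\IIm s-t|\le3e^{j/500}.
\]
Integrating (\ref{moll}) over this rectangle, we see that such $t$ have $\PP^*$-measure $O(\ell^5e^{-j/125})$. The sum over the integers $j\in[Y-1,U^2]$ is $o(1)$, since $Y/L\to\infty$. \eop

\st{Theorem 2} \emph{For large $T$ and for either sign,}
\[
\PP\bigl(\pm S(t+u)>L\ \text{ for all }|u|\le h\bigr)\ge\tfrac14\exp\bigl(-L^{(1+2\vep)\vk}\bigr).
\]

\pf We treat the plus sign. For the other sign one replaces $m_p$ by $-m_p$. By (\ref{cs}), it is enough to show that the event has $\PP^*$-measure at least $\frac12$.

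Take $x=T^{2/Y}$, so that $2/\ln x=Y/\ell$. If $\delta>Y/\ell$, then $h+x^{3\delta}/\ln x\le T^{\delta/500}$. Thus, outside the exceptional set of Lemma 8, Lemma 5 applies at every point $\tau=t+u$, $|u|\le h$, that is not an ordinate. The proper prime powers contribute $O(L)$. We get
\begin{equation}\label{SQ}
\pi S(t+u)=\IIm Q_1(t+u)+O\bigl(|Q_2(t+u)|+Y\bigr),
\end{equation}
where
\[
Q_i(\tau)=\sum_{p\le x^3}g_i(p)p^{-1/2-i\tau},\qquad g_i(p)\ll1 .
\]
For $p\le y$, both $g_1(p)-1$ and $g_2(p)$ are $O(\ln y/\ln x)$, and $\ln y/\ln x=\ell^{-1+o(1)}$.

Fix $u$. Let $q_i(u)=\sum_{p\le y}g_i(p)m_pp^{-1/2-iu}$; this is the mean of $Q_i$ under the density $|R(X)|^2$. Since $\sum|m_p|p^{-1/2}\ll A\sqrt L=\ell^{\,o(1)}$, Lemma 7 gives
\begin{equation}\label{means}
\IIm q_1(u)\ge L^{1+2\vep-o(1)},\qquad q_2(u)=o(1).
\end{equation}
Put $f(t)=Q_i(t+u)-q_i(u)$ and $n=[L]$. Under the same density, $f(X)$ is a sum of independent centred variables of size $O(p^{-1/2})$. Hoeffding's inequality gives
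\[
\mathbb E|f(X)|^{2n}|R(X)|^2\le(CnL)^n
\]
with an absolute constant $C$. We have $\|f\|_{4n}\ll AL$, so by (\ref{trunc}) the bound persists, with a larger $C$, when $R$ is replaced by $R_J$. Moreover $x^ny^J=T^{o(1)}$, so (\ref{mv}) transfers it to the mean over $t$. Hence
\[
\PP^*(|f|>Y)\ll(CL^2/Y^2)^n\ll\ell^{-3}.
\]

We use this at the $O(H\ell)$ points $u$ of a grid of step at most $1/\ell$ that contains $\pm h$. By (\ref{SQ}) and (\ref{means}), outside a set of $\PP^*$-measure $o(1)$ we have $S(t+u)>L+1$ at all grid points. Since $N(t)$ is monotone, for neighbouring grid points $\tau'<\tau''$ and $\tau'\le\tau\le\tau''$ we have $S(\tau')-1\le S(\tau)\le S(\tau'')+1$. This extends the bound to the whole interval. \eop

\head{\S\,4. Gaps between Sign Changes and Exceptions to Gram's Law}

From $\alpha'(H)=-\frac\pi2\sin\alpha$ we get
\begin{equation}\label{der}
1\le\frac d{dH}\ln\vk(H)\le\frac\pi2 .
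\end{equation}
In particular $\vk(H+o(1))\sim\vk(H)$. Note also that a factor $\ell^{O(1)}$, or an added term $\ell^{O(1)}$, is absorbed by the right side of (\ref{main}).

\st{Theorem 3} \emph{For fixed $r\ge0$ and for $H$ in the range \emph{(\ref{range})},}
\[
M_r(T,H)=T\exp\bigl(-L^{(1+o(1))\vk(H)}\bigr).
\]

\pf Passing from $[t,t+H]$ to $[t-h,t+h]$ changes the measure by at most $H$. The upper bound follows from Theorem 1 and the lower bound from Theorem 2, since $\vep$ is arbitrary. \eop

\st{Corollary} \emph{Let $\nu(T,H)$ be the number of maximal intervals of constant sign of $S$ that meet $[T,2T]$ and have length at least $H$. Under the condition \emph{(\ref{range})},}
\[
\nu(T,H)=T\exp\bigl(-L^{(1+o(1))\vk(H)}\bigr).
\]

\pf Each such interval, with at most two exceptions, contributes at least $1/\ell$ to $M_0(T,H-1/\ell)$. Each contributes at most $1$ to $M_0(T,H)-M_0(T,H+1)$, and shorter intervals contribute nothing. So
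\[
M_0(T,H)-M_0(T,H+1)\le\nu(T,H)\le\ell M_0(T,H-1/\ell)+2 .
\]
By Theorem 3 and (\ref{der}), $M_0(T,H+1)=o(M_0(T,H))$. The assertion follows. \eop

\st{Theorem 4} \emph{Let $H$ satisfy \emph{(\ref{range})} and let $m=[H\ell/(2\pi)]$. The number of $n$ with $T<t_n\le2T$ for which none of the ordinates $\gamma_{n+1},\ldots,\gamma_{n+m}$ obeys Gram's law equals}
\[
T\exp\bigl(-L^{(1+o(1))\vk(H)}\bigr).
\]

\pf We pass from the ordinates to the values of $S$ at Gram points, as in \cite[Lemma 2]{Kor10}. We have $N(t_j)=j+S(t_j)$. The inequality $\gamma_j\le t_j$ means $N(t_j)\ge j$, and $\gamma_j>t_{j-1}$ means $N(t_{j-1})\le j-1$. Hence $\gamma_j$ obeys Gram's law if and only if
\begin{equation}\label{gram}
S(t_{j-1})\le0\le S(t_j).
\end{equation}
Further, $S(t_{j-1})-1\le S\le S(t_j)+1$ on $[t_{j-1},t_j]$. In our range $t_j-t_{j-1}=2\pi\ell^{-1}(1+O(1/\ell))$, so $t_{n+m}-t_n=H+O(H/\ell)$. Put $H_\pm=H\pm\ell^{-1/2}$.

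Suppose that $n$ is counted in the theorem. By (\ref{gram}), once a term of the sequence $S(t_n),\ldots,S(t_{n+m})$ is not positive, all later terms are negative. So $[t_n,t_{n+m}]$ consists of an interval where $S\ge0$ followed by an interval where $S\le1$; either may be empty. Thus $[t,t+H_-]$ has the property of Theorem 1, with $r=1$, for every $t\in[t_n,t_{n+1}]$. This gives the upper bound.

Conversely, suppose that $S>L$ on $[t,t+H_+]$ and $t_{n-1}<t\le t_n$. Then (\ref{gram}) fails for $n<j\le n+m$. Each $n$ arises from a set of $t$ of measure $O(1/\ell)$, so Theorem 2 gives the lower bound. \eop

\st{Remark} The restriction $H=o(\ln L)$ is used to ensure that $\lambda$ and $\ln U$ are $L^{o(1)}$. For $H$ of order $\ln\ln\ln T$ the losses in Lemmas 6 and 7 affect the main term, and we make no assertion in that range.

\end{document}
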